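# Grohe's theorem for quantified conjunctive queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify model checking for every recursively enumerable, bounded-arity class of quantified conjunctive sentences, with no restriction on self-joins or quantifier alternation. If the sentences can be rewritten with a bounded number of variables, the problem is in polynomial time. Otherwise it is W[1]-hard or coW[1]-hard. The minimum number of variables is computable, and it does not drop if we allow first-order logic or infinitary counting logic. We also classify classes of unbounded arity with boundedly many universal variables per atom. The main tool is a reduction that eliminates self-joins under arbitrary alternation. Finally, we prove the conjecture of Adler and Weyer that rewriting formulas of bounded first-order tree-width with boundedly many variables requires a non-elementary blow-up.

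## 1. Introduction

A *quantified conjunctive* (QC) sentence is built from relational atoms using ∧, ∃ and ∀. For a class Φ of sentences, MC(Φ) is the following problem: given a sentence φ, promised to lie in Φ, and a finite structure A, decide whether A ⊨ φ. The parameter is |φ|. We want to know for which Φ this problem is tractable.

### Previous results

Without ∀, the answer is known. Dalmau, Kolaitis and Vardi [16] and Grohe [20] showed that, assuming FPT ≠ W[1], a bounded-arity class of conjunctive queries is tractable exactly when its cores have bounded treewidth. Chen [7] extended this to existential positive sentences. For unbounded arity, fixed-parameter tractability is characterized by submodular width. This is due to Marx [24] for hypergraph classes and to Chen, Gottlob, Lanzinger and Pichler [11] for query classes. Lanzinger [23] recently based the lower bound on FPT ≠ W[1].

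With ∀, sufficient conditions were given by Chen and Dalmau [9], Adler and Weyer [2], and Abo Khamis, Ngo and Rudra [1]. The known classifications cover two kinds of classes.

- Chen and Dalmau [10] classified classes specified by a quantifier prefix and a graph. Chen [8] extended this to graph-like first-order classes. These classes are closed under changing the relation symbol of an individual atom, so they cannot benefit from repeated symbols (*self-joins*).
- Chen and Marx [13] allowed self-joins in *block-sorted* sentences, where variables of the same sort lie in the same quantifier block. In ordinary one-sorted logic this excludes alternation.

The related problem of minimizing the number of variables is decidable for existential positive sentences and undecidable for positive sentences [4]. Chen and Mengel [15] solved it up to a set of syntactic rewriting rules, and [28] treats self-join-free QC sentences. Entailment between QC sentences is decidable [12], and in fact NP-complete [5].

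### New results

A *core* of φ is obtained by deleting atoms for as long as the sentence remains equivalent to φ. Cores are computable. Section 2 defines two syntactic measures: w, based on treewidth, and sw, based on submodular width.

**Theorem A.** *Let Φ be a recursively enumerable class of QC sentences of bounded arity. If w(core φ) is bounded on Φ, then MC(Φ) is in polynomial time. Otherwise MC(Φ) is W[1]-hard or coW[1]-hard.*

**Theorem B.** *For every QC sentence φ and every k ≥ 1, the following are equivalent.*

1. *w(core φ) ≤ k.*
2. *φ is equivalent to a QC sentence with k variables.*
3. *On finite structures, φ is equivalent to a first-order sentence with k variables.*
4. *On finite structures, φ is equivalent to a sentence of the infinitary counting logic $C^k_{\infty\omega}$.*

*Deciding these conditions is in NP, and is NP-complete for each fixed k ≥ 2.*

Thus, if FPT ≠ W[1], three properties of Φ in Theorem A coincide: polynomial time, fixed-parameter tractability, and expressibility with boundedly many variables. By [2, Section 5], w(core φ) − 1 is also the least first-order tree-width of any sentence equivalent to φ. We claim no novelty for width minimization in the self-join-free case.

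**Theorem C.** *Let Φ be a recursively enumerable class of QC sentences of arbitrary arity. Assume that either*

*(i) the number of universal variables per atom is bounded, or*

*(ii) every variable has its own sort and every atom has its own relation symbol.*

*If sw(core φ) is bounded on Φ, then MC(Φ) is fixed-parameter tractable. Otherwise it is W[1]-hard or coW[1]-hard.*

Case (ii) is quantified constraint satisfaction with a prescribed prefix and hypergraph. It gives the optimal form of the hypergraph extension proposed in the conclusion of [2]. Some assumption like (i) or (ii) is needed. If a one-sorted sentence ψ has r variables, then $\psi\wedge\forall x_1\dots x_r\,P(x_1,\dots,x_r)$ is easy merely because its models have size at least $|A|^r$.

Section 8 extends the classification to Boolean combinations of QC sentences, and shows that it fails when disjunction is unrestricted. It also proves the conjecture of [2] and answers the accompanying algorithmic question.

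### The main step

We show that a core is as hard as its self-join-free version (Theorem 4.1). In the presence of self-joins, the existential player can satisfy one atom with a tuple intended for another. He thereby uses a map from atoms to atoms, and this map can depend on the whole play.

A product with a fixed finite structure rules out all maps except automorphisms. Treating the automorphisms by a further product would put the order of the automorphism group in the exponent. Instead, we let existential elements record a bounded amount of the history of the play, and we choose automorphisms coherently along each branch of the sentence. The universe then grows only by a factor depending on φ.

## 2. Preliminaries

Signatures are relational and may be many-sorted; one-sorted logic is a special case. Sorts are nonempty, arities are positive, and QC sentences contain no equalities. Relations are given as lists of tuples. In running times and size bounds, f denotes a computable function. A formula *has k variables* if every subformula has at most k free variables. Up to renaming, this is the usual notion.

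We put input sentences in prenex form, which takes polynomial time. Truth is described by the usual game between players ∃ and ∀, and a complete play is an assignment to all variables. Playing coordinatewise shows that every QC sentence φ satisfies

$$A\times M\models\varphi\iff A\models\varphi\ \text{ and }\ M\models\varphi. \tag{1}$$

### Entailment and cores

The following lemma is due to Bova and Mogavero [5]. We include a proof that covers many-sorted logic.

**Lemma 2.1.** *For QC sentences, entailment coincides with entailment on finite structures and is in NP.*

*Proof.* Skolemize φ and ¬ψ, obtaining $\forall\bar x\bigwedge_i a_i$ and $\forall\bar y\bigvee_j\neg b_j$. Let α assign to each $b_j$ an atom $a_{\alpha(j)}$ with the same relation symbol. Let $\Sigma_\alpha$ be the system that equates the arguments of each $b_j$ with those of a copy of $a_{\alpha(j)}$ in fresh variables. If some $\Sigma_\alpha$ is unifiable, then φ ⊨ ψ. This is an NP condition.

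Suppose that none is unifiable. We construct a finite algebra in which no $\Sigma_\alpha$ has a solution. Interpreting the relations by all instances of the $a_i$ then gives a finite model of φ ∧ ¬ψ.

Let m bound the number of subterms of each system. Each sort consists of the ordered trees of depth at most 2m such that:

- degrees are bounded by the largest arity of a function symbol;
- each node is labelled by a function symbol and a colour;
- the colour of the root occurs nowhere else in the tree.

Add a constant symbol if necessary, and use more colours than such a tree can have nodes. To apply a function symbol, cut the arguments at depth 2m − 1 and place them under a new root. Label this root with the symbol and the least unused colour.

Let ∼ be the least equivalence on the subterms of $\Sigma_\alpha$ that contains the equations and is closed under decomposition: $g(\bar s)\sim g(\bar t)$ implies $s_i\sim t_i$. Since unification fails, one of the following holds [25].

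- Two equivalent terms have different head symbols.
- There is a cycle $s_0,\dots,s_\ell=s_0$, with $1\le\ell\le m$, in which each $s_{i+1}$ is equivalent to an argument of $s_i$.

The relation ∼ is reached in at most m rounds of decomposition, and each round loses one level of agreement between values. So, under a solution, equivalent terms have values that agree down to depth m. This excludes the first case. In the second case, the root label of the value of $s_0$ would reappear at depth ℓ, which is impossible. ∎

A sentence is *irredundant* if deleting any atom gives an inequivalent sentence. By Lemma 2.1, we can compute from φ an equivalent irredundant sentence, core φ, by deleting atoms.

### Block sentences

We use a form of quantifier pushing, in the spirit of [2, 8, 10]. Consider a rooted tree whose nodes are called *blocks*. Each block t carries sets of variables $X_t$ and $Y_t$, all pairwise disjoint, and a set of atoms $\mathrm{At}_t$. Put

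$$\beta_t=\bigwedge \mathrm{At}_t\wedge\bigwedge_{u\text{ child of }t}\varphi_u,\qquad \psi_t=\exists Y_t\,\beta_t,\qquad \varphi_t=\forall X_t\,\psi_t .$$

The *conjuncts* of t are the atoms of $\mathrm{At}_t$ and the formulas $\varphi_u$ of its children. We call $\varphi_{\rm root}$ a *block sentence* if it is a sentence, every variable occurs in an atom, $X_t$ is empty exactly at the root, and every non-root block is of one of two kinds.

- *Atomic:* $Y_t=\emptyset$, there are no children, and $\mathrm{At}_t$ is a single atom.
- *Proper:* $Y_t\ne\emptyset$, and the sets $\mathrm{free}(\gamma)\cap Y_t$, for γ a conjunct of t, are nonempty and form a connected hypergraph on $Y_t$.

Let $F_t=\mathrm{free}(\varphi_t)$. The *interface* of t is $I_t=\mathrm{free}(\psi_t)=F_t\cup X_t$. "Below t" means in the subtree rooted at t, including t itself. Let $Z_t$ be the set of existential variables quantified below t.

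**Lemma 2.2.** *A prenex QC sentence can be turned in polynomial time into an equivalent block sentence, its* block form. *A universal variable may be split into copies, which lie in pairwise incomparable blocks. The transformation preserves irredundancy and satisfies:*

*(O) In the original prefix, every variable of $X_t$ comes after every variable of $F_t$.*

*Proof.* Process the prefix from the inside out. Maintain a conjunction of *units*, which are like non-root blocks except that X may be empty. Initially each atom is a unit.

For ∀x, add x to the set X of every unit in which x is free.

For ∃y, merge all units in which y is free, if there are any, into one unit with X = ∅. The merged units with X ≠ ∅ become its children. The other merged units contribute their conjuncts and their sets Y. Add y to the resulting set Y. Every conjunct meets Y, and Y is connected through y.

At the end, merge all units in the same way, with no new variable, to form the root. Rename the copies of universal variables apart.

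Free variables of a unit are always unprocessed, which gives (O). Every step remains valid if an atom is replaced by "true", so irredundancy is preserved. ∎

**Lemma 2.3.** *If t is proper, then every atom below t contains a variable of $Z_t$, and the traces of these atoms on $Z_t$ form a connected hypergraph.*

*Proof.* Use induction from the leaves. Atoms of t and of its atomic children meet $Y_t$. Let u be a proper child. By induction, every atom below u meets the connected set $Z_u$. Every variable of the nonempty set $F_u\cap Y_t$ occurs in such an atom, so it is joined to $Z_u$. The claim now follows because t is proper. ∎

### The two widths

Let $H_t$ be the hypergraph on $I_t\cup Y_t$ whose edges are $I_t$ and the sets free(γ), for γ a conjunct of t. Let $H_t[Y_t]$ consist of the nonempty traces of these edges on $Y_t$. For a prenex sentence φ, use its block form to define

$$\mathrm w(\varphi)=1+\max_t \mathrm{tw}(H_t),\qquad \mathrm{sw}(\varphi)=\max_t\max\{\rho^*(I_t),\ \mathrm{subw}(H_t[Y_t])\}.$$

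Here $\rho^*(I_t)$ is the least weight of a fractional cover of $I_t$ by the atoms of the prenex sentence φ, with copies identified with their originals. Submodular width, subw, is as in [24]. We use it only through the following results on constraint satisfaction problems (CSPs) of size N, parameterized by their hypergraph H.

- **(R1)** [20] CSP is W[1]-hard on every recursively enumerable class of hypergraphs with bounded edge size and unbounded treewidth.
- **(R2)** [23, 24] CSP is W[1]-hard on every recursively enumerable class of hypergraphs with unbounded submodular width.
- **(R3)** [24] If subw(H) ≤ c, then CSP is solvable in time $f(H)N^{O(c)}$.
- **(R4)** [21] If H has a fractional edge cover of weight c, then there are at most $N^c$ solutions, and they can be listed in time $N^{c+O(1)}$.

## 3. Rigidity of cores

**Lemma 3.1.** *Let θ and θ′ be equivalent block sentences, in each of which every relation symbol occurs exactly once. Then they are equal up to renaming variables and reordering.*

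*Proof.* A *position* p is a relation symbol together with an argument index. Let v(p) and v′(p) be the variables at position p in θ and θ′. Any set of assignments to the variables of θ defines a structure: each relation consists of the tuples that these assignments give to its atom.

*Existential variables.* Let every sort be a copy of $\mathrm{var}(\theta)\cup\{*\}$. Take all assignments that give each existential variable y the value y. The resulting structure satisfies θ, and hence θ′. If v(p) = y is existential, then position p always holds y. So v′(p) is existential and must take the value y. By symmetry, the two sentences have the same existential positions and the same equalities among them. Rename so that v and v′ agree on these positions.

*Universal variables.* Fix $x\in X_t$ in θ. Let every sort be {0,1}, and take all assignments in which every variable of $Z_t$ equals x. This structure satisfies θ, and hence θ′.

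In an assignment satisfying the atoms of θ′, all variables of $Z_t$ and all v′(p) with v(p) = x have a common value. For proper t this follows from Lemma 2.3. For atomic t it holds because all these positions lie in one atom.

Distinct universal variables can be given distinct values, so these v′(p) are a single variable x′. Every $z\in Z_t$ must copy x′, so it lies in the scope of x′ in θ′. By symmetry, x ↦ x′ is a bijection that preserves the set Sc(x) of existential variables in the scope of x.

*The tree.* These data determine the block tree.

- Proper blocks correspond to the distinct nonempty sets $\mathrm{Sc}(x)=Z_t$, ordered by inclusion. This determines their sets $X_t$ and $Y_t$, and also $Y_{\rm root}$.
- Atomic blocks correspond to atoms that contain a universal variable with empty Sc. Those variables form $X_t$.
- An atom, or its atomic block, is attached to the lowest block t such that $Y_t$ meets the atom. If there is no such block, it is attached to the root. ∎

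Now fix an irredundant block sentence φ. An *automorphism* is a sort-preserving permutation π of the variables, together with an automorphism of the rooted tree, such that

$$\pi X_t=X_{\pi t},\qquad \pi Y_t=Y_{\pi t},\qquad \pi\mathrm{At}_t=\mathrm{At}_{\pi t}.$$

Let Γ be the group of automorphisms.

For each atom $a=R(\bar v_a)$, introduce a new symbol $S_a$ with the same sorts as R. A *relabelling* is a map α from atoms to atoms that preserves relation symbols. Let $\varphi^\alpha$ be φ with each atom a replaced by $S_{\alpha(a)}(\bar v_a)$. Every automorphism induces a relabelling, which we denote by the same letter.

**Lemma 3.2.** *If a relabelling α is not induced by an automorphism, then there is a finite structure $M_\alpha\models\varphi^{\rm id}\wedge\neg\varphi^\alpha$.*

*Proof.* Let $\mathcal E=\{\alpha:\varphi^{\rm id}\models\varphi^\alpha\}$. By Lemma 2.1, it suffices to show that every member of $\mathcal E$ is induced by an automorphism.

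Let $\alpha\in\mathcal E$ and let γ be any relabelling. Substituting $S_{\gamma(a)}$ for each $S_a$ gives

$$\varphi^\gamma\models\varphi^{\gamma\alpha}. \tag{2}$$

Hence $\mathcal E$ is closed under composition.

Every $\alpha\in\mathcal E$ is surjective. Suppose that it misses a, and let A be a model of φ with a deleted. Interpret $S_a$ as the full relation, and every other $S_b$ as the relation that A assigns to the symbol of b. Then $\varphi^{\rm id}$ holds, so $\varphi^\alpha$ holds. Since $\varphi^\alpha$ does not use $S_a$, we get A ⊨ φ. This contradicts irredundancy.

Thus $\mathcal E$ is a finite group of permutations. For $\alpha\in\mathcal E$, applying (2) to $\alpha^{-1}$ gives $\varphi^\alpha\models\varphi^{\rm id}$. So the two sentences are equivalent. By Lemma 3.1, a renaming π turns $\varphi^\alpha$ into $\varphi^{\rm id}$. It maps $\bar v_a$ to $\bar v_{\alpha(a)}$, so it is an automorphism inducing α. ∎

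## 4. Eliminating self-joins

For a block sentence φ, let $\varphi^*$ be obtained by giving every variable its own sort and every atom its own relation symbol. A structure B for $\varphi^*$ consists of a set $B_v$ for each variable v and a relation $B_a$ for each atom a.

We call a map between structures *local* if it has the following form.

- There is a fixed finite set of tags. Each tag has an output sort, and is either bare or attached to an input sort.
- The output elements are the bare tags and the pairs (tag, b), where b lies in the attached sort.
- Whether a tuple belongs to an output relation depends only on its tags and on the quantifier-free type, with equality, of its input elements.

**Theorem 4.1.** *Let φ be an irredundant block sentence with at most q universal variables per atom. There are two maps B ↦ A, each satisfying*

$$A\models\varphi\iff B\models\varphi^*.$$

*The first is local. The second is computable from φ and B in time $f(\varphi)\|B\|^{O(q+1)}$.*

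The proof occupies the rest of this section.

### Histories

Let U be the set of universal variables. Let $V_t$ be the set of variables quantified on the path from the root to t, including t, and let $U_t=U\cap V_t$. A *history at t* is a map $h:U_t\to U\cup\{\bot\}$. We write $h_s$ for the restriction of a map h to $U_s$.

We define recursively which histories are *legal*, and we choose an automorphism $g_h\in\Gamma$ for each legal h.

- The empty history at the root is legal, and its automorphism is the identity.
- Let t have parent s. A history h at t is legal if $h_s$ is legal and some $g\in\Gamma$ agrees with $g_{h_s}$ on $V_s$ and with h on $X_t$. Fix one such g as $g_h$.

By construction, for legal h at t and every ancestor s of t,

$$g_h=h\ \text{ on }U_t,\qquad g_h=g_{h_s}\ \text{ on }V_s. \tag{3}$$

### The structure C

We define a structure C with the sorts of φ and the symbols $S_a$. It has two kinds of elements.

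- A *challenge* is a pair (x, b) with $x\in U$ and $b\in B_x$. It has the sort of x. Its *label* and its *colour* are both x.
- A *response* is a triple (y, h, b) with $y\in Y_t$ and h a history at t. It has the sort of y and label ⊥. If h is legal, then $b\in B_{g_h(y)}$ and the colour is $g_h(y)$. Otherwise b = ⊥ and there is no colour.

In both cases b is the *value*. We write λ, col and val for label, colour and value. Sorts that no variable uses receive a dummy element.

Let $a\in\mathrm{At}_t$, and let e assign elements of C to the variables of a. Put $e(\bar v_a)$ into $S_a^C$ if there is a history h at t, called a *witness*, such that:

- **(C1)** $\lambda(e(x))=h(x)$ for each universal variable x of a.
- **(C2)** $e(y)$ has the form $(y,h_s,\cdot)$ for each existential variable $y\in Y_s$ of a.
- **(C3)** If h is legal, then $\mathrm{val}(e(\bar v_a))\in B_{g_ha}$.

The map B ↦ C is local. For the second map in the theorem we strengthen (C3) as follows.

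- **(C4)** Let s be the lowest block on the path to t for which $h_s$ is legal, and let $g=g_{h_s}$. Some assignment b that satisfies the atom ga in B has $b(gv)=\mathrm{val}(e(v))$ for all variables $v\in V_s$ of a.

Under (C4), a tuple of $S_a^C$ is determined by h, one tuple of $B_{ga}$, and at most q further elements. So this version of C can be computed within the stated time. The next two lemmas hold for both versions.

**Lemma 4.2.** *If $B\models\varphi^*$, then $C\models\varphi^{\rm id}$.*

*Proof.* Fix Skolem functions for $\varphi^*$ in B. For $y\in Y_t$, the function $\mathrm{sk}_y$ takes an assignment to $U_t$.

Let e assign elements of C to U, and put $h=\lambda\circ e$. Let $y\in Y_t$. If $h_t$ is illegal, set $e(y)=(y,h_t,\bot)$. Otherwise let $g=g_{h_t}$. The equations $b(gx)=\mathrm{val}(e(x))$, for $x\in U_t$, define an assignment b to $U_{gt}$ in B. Set

$$e(y)=(y,h_t,\mathrm{sk}_{gy}(b)).$$

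This depends only on the values of e on $U_t$, so it defines Skolem functions in C.

For $a\in\mathrm{At}_t$, the history $h_t$ satisfies (C1) and (C2). Take s and g as in (C4). By (3), the assignment $gv\mapsto\mathrm{val}(e(v))$ on $V_{gs}$ follows the Skolem functions of B. Extend it to a complete assignment that follows them. The extension satisfies every atom, including ga. This proves (C4), and hence (C3). ∎

From now on, play the game in a fixed prenex order that lists parents before children and $X_t$ immediately before $Y_t$.

**Lemma 4.3.** *If $B\not\models\varphi^*$, then ∀ has a single strategy in C under which no play satisfies all atoms of $\varphi^\pi$ for any $\pi\in\Gamma$.*

*Proof.* We first show that ∃ cannot misreport the history. Suppose that an assignment e′ satisfies all atoms of $\varphi^{\rm id}$, and choose a witness for each atom. Fix $x\in X_s$. If two atoms below s share a variable of $Z_s$, their witnesses agree at x by (C2). By Lemma 2.3, the witnesses of all atoms below s therefore agree at x; for atomic s this is trivial. One of these atoms contains x, so by (C1) the common value is $\lambda(e'(x))$. Hence the witness of each atom of $\mathrm{At}_t$ is $(\lambda\circ e')_t$.

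Now let a play e satisfy all atoms of $\varphi^\pi$. Apply the preceding paragraph to $e'=e\circ\pi^{-1}$, and put $h=\lambda\circ e'$. Conditions (C1)–(C3) and (3) give two facts.

- **(a)** If $h_{\pi t}$ is legal with automorphism g, then $\mathrm{col}(e(v))=g\pi v$ for all $v\in V_t$, and $\mathrm{val}(e(\bar v_a))\in B_{g\pi a}$ for all $a\in\mathrm{At}_t$.
- **(b)** The history $h_{\pi t}$ is legal if t is the root, or if e(y) has a colour for some $y\in Y_t$.

Suppose the lemma fails. Since the game is finite, ∃ has a strategy under which every play satisfies all atoms of some $\varphi^\pi$. Here π may depend on the play.

Consider a position e that follows this strategy and ends just after $Y_t$. Call it *good at t* if there is $\sigma\in\Gamma$ such that:

1. $\mathrm{col}(e(v))=\sigma v$ for all $v\in V_t$;
2. the assignment b on $V_{\sigma t}$ given by $b(\sigma v)=\mathrm{val}(e(v))$ satisfies the atoms of $\mathrm{At}_{\sigma t}$ in B;
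3. b falsifies $\beta^*_{\sigma t}$ in B.

There is a good position at the root. Let ∃ play $Y_{\rm root}$, complete the play arbitrarily according to his strategy, and take for σ a resulting π. Conditions 1 and 2 follow from (a). Condition 3 holds because $B\not\models\varphi^*$.

We show that a good position at t extends to a good position at a child of t. This is a contradiction, since the tree is finite.

By conditions 2 and 3, there is a child u of t such that b falsifies $\varphi^*_{\sigma u}$. In particular, t is not atomic. Extend b to $X_{\sigma u}$ so that it falsifies $\psi^*_{\sigma u}$. Player ∀ moves arbitrarily until $X_u$ is reached, and then plays

$$e(x)=(\sigma x,\ b(\sigma x))\qquad(x\in X_u).$$

Let ∃ answer on $Y_u$. Consider any completion of this position under his strategy, with associated π and h.

By condition 1 and (b), $h_{\pi t}$ is legal. By condition 1 and (a), its automorphism agrees with $\sigma\pi^{-1}$ on $V_{\pi t}$. By the choice of ∀'s moves, h agrees with $\sigma\pi^{-1}$ on $X_{\pi u}$. So $\sigma\pi^{-1}$ shows that $h_{\pi u}$ is legal.

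Let g be the automorphism of $h_{\pi u}$, and put $\sigma'=g\pi$. Then σ′ agrees with σ on $V_t\cup X_u$. Since $X_u\neq\emptyset$, it follows that $\sigma'u=\sigma u$. By (a), conditions 1 and 2 hold for u and σ′. The corresponding assignment extends b to $Y_{\sigma u}$. As b falsifies $\psi^*_{\sigma u}=\exists Y_{\sigma u}\,\beta^*_{\sigma u}$, condition 3 holds too. ∎

### Proof of Theorem 4.1

Let $P=C\times\prod_\alpha M_\alpha$, where α ranges over the relabellings not induced by automorphisms. The structures $M_\alpha$ depend only on φ and can be found by exhaustive search. Let A have the universe of P, and put

$$R^A=\bigcup\{S_a^P : a\text{ is an atom with symbol }R\}.$$

Locality and the running time are inherited from the two versions of C.

If $B\models\varphi^*$, then every factor satisfies $\varphi^{\rm id}$. By (1), so does P, and hence A ⊨ φ.

Suppose $B\not\models\varphi^*$. In coordinate C, player ∀ uses the strategy of Lemma 4.3. In coordinate $M_\alpha$, she uses a winning strategy against $\varphi^\alpha$. Suppose a resulting play e satisfies all atoms of φ in A. For each atom a, choose α(a) with the same symbol and with $e(\bar v_a)\in S^P_{\alpha(a)}$. Then every coordinate of e satisfies all atoms of $\varphi^\alpha$. This is impossible in C if α is induced by an automorphism, and impossible in $M_\alpha$ otherwise. So $A\not\models\varphi$. ∎

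## 5. Two devices for self-join-free sentences

Our lower bounds construct structures for $\varphi^*$ by two devices. A variable whose domain is not specified has a one-element domain.

**Isolation.** Fix a block t, and give the full relation to every atom that is not below t. Then $\varphi^*$ holds if and only if $Q_t\psi^*_t$ does, where $Q_t$ quantifies $I_t$ as in φ. The prefix $Q_t$ ends with $\forall X_t$.

**Stars.** Let u be proper. Suppose we are given domains $B_v$ for $v\in I_u$, a nonempty set W, and relations $P_v\subseteq B_v\times W$. Give all variables of $Z_u$ the domain W. Let each atom below u require that its variables in $Z_u$ have a common value ω, and that $P_v(v,\omega)$ holds for each of its variables $v\in I_u$. By Lemma 2.3, $\psi_u^*$ then defines

$$\exists\omega\in W\ \bigwedge_{v\in I_u}P_v(v,\omega).$$

## 6. Proof of Theorem B

Replace φ by the block form of its core.

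For 1 ⇒ 2, rewrite each block t as follows. Root an optimal tree decomposition of $H_t$ at a bag containing $I_t$. Attach each conjunct to a bag containing its free variables, and quantify each $y\in Y_t$ at the highest bag containing it. Every new subformula has its free variables within one bag.

The implications 2 ⇒ 3 ⇒ 4 are immediate.

For 4 ⇒ 1, write $A\equiv_kA'$ if Duplicator wins the bijective k-pebble game. In each round, Spoiler lifts a pair of pebbles, Duplicator chooses a sort-preserving bijection, and Spoiler places the pair on an element and its image. The pebbles must always define a partial isomorphism. Such structures satisfy the same $C^k_{\infty\omega}$ sentences [22].

Local maps preserve $\equiv_k$: Duplicator keeps the tags and applies her bijection to the input elements. By Theorem 4.1, it therefore suffices to prove the following.

**Proposition 6.1.** *If $\mathrm{tw}(H_t)\ge k$ for some block t, then there are finite structures $B\equiv_kB'$ on which $\varphi^*$ has different truth values.*

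We use the construction of Cai, Fürer and Immerman [6, 17]. Let K be a connected graph of treewidth at least k, and let $c:V(K)\to\mathbb F_2$. The structure CFI(K, c) has a sort for each vertex v. This sort consists of the vectors $\xi\in\mathbb F_2^{E(v)}$ with sum c(v), where E(v) is the set of edges at v. For each edge e, a binary relation between the sorts of its ends says that ξ(e) = ξ′(e).

If c and c′ differ at exactly one vertex, then $\mathrm{CFI}(K,c)\equiv_k\mathrm{CFI}(K,c')$. We recall the argument. A robber can evade k cops on K [27]. Place the cops on the pebbled sorts. Duplicator maintains a vector $d\in\mathbb F_2^{E(K)}$, initially zero, with two properties:

- pebbled pairs have the form $(\xi,\xi+d|_{E(v)})$;
- the sum of d over E(v) equals c(v) + c′(v) at every vertex except the robber's.

When a pebble is lifted, let $p_v$ be the edge vector of the robber's escape path if that cop heads for v. Duplicator translates sort v by $(d+p_v)|_{E(v)}$. The path avoids the other cops and does not end at v. So this is a bijection between the two sorts, and both properties persist.

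We also use an elementary fact. On a connected graph, edge bits with prescribed sums at the vertices exist exactly when these sums add up to zero.

*Proof of Proposition 6.1.* Suppose first that t is atomic. Its atom has more than k distinct variables. Take one-element sorts and full relations for B, and obtain B′ by emptying the relation of this atom. The identity bijection wins the game.

Otherwise, let G be the graph on $I_t\cup Y_t$ that joins two variables if they are free in a common conjunct of t and at least one of them lies in $Y_t$. The primal graph of $H_t$ is G together with a clique on $I_t$.

Given domains $B_v$ for the vertices of G and a binary constraint on each edge, we can make $\beta_t^*$ express the conjunction of these constraints. To do so, let each conjunct enforce the set J of edges among its free variables. This is direct for atoms and atomic children, and trivial if J is empty.

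For a proper child u, orient the edges of J and give one variable $x\in X_u$ the domain J. Use a star with

$$W=\{(pp',b):pp'\in J,\ b\in B_p\}.$$

The element (pp′, b) requires that x = pp′, that p = b, and that b and the value of p′ satisfy the constraint on pp′. Quantifying x universally enforces all of J. Finally, isolate t.

In both cases below, the resulting structure is a local image of CFI(K, c). So it suffices to show that the truth of $\varphi^*$ depends nontrivially on $\Sigma c=\sum_vc(v)$ and on nothing else.

*The root.* Let K be a component of G with treewidth at least k. Use the sorts and relations of CFI(K, c) on K, and trivial constraints elsewhere. Then $\varphi^*$ holds if and only if Σc = 0.

*A proper block.* We clone the existential part, as is done for counting answers in [19]. Let K consist of $N=1+\binom{|I_t|}{2}$ copies of G, glued along $I_t$. Each copy of $Y_t$ is connected and has a neighbour at every vertex of $I_t$. So K is connected. Contracting one copy for each pair of vertices in $I_t$ shows that the primal graph of $H_t$ is a minor of K. Hence tw(K) ≥ k.

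Give each $v\in I_t$ its sort in CFI(K, c). Give each $y\in Y_t$ the disjoint union of the sorts of its N copies. The constraints say that adjacent variables of $Y_t$ use the same copy, and that adjacent variables agree on the corresponding edge of K.

Fix an assignment to $I_t$. Let $s_j$ be the sum of its bits on the edges entering the j-th copy of $Y_t$, and let $c_j$ be the sum of c on that copy. Then $\psi_t^*$ holds if and only if $s_j=c_j$ for some j. Since K has no edges inside $I_t$,

$$\sum_{j=1}^N(s_j+c_j)=\Sigma c.$$

If Σc ≠ N in $\mathbb F_2$, some summand is always zero. So $\varphi^*$ holds.

If Σc = N, consider the last variable x of $Q_t$, which is universal. It has an edge into every copy. Whatever was played earlier, ∀ can choose its bits so that $s_j+c_j=1$ for all j. Summing these equations shows that the chosen vector has sum c(x), so it is a legal move. Hence $\varphi^*$ fails. ∎

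For membership in NP, guess a set of atoms to delete, an entailment certificate from Lemma 2.1, and tree decompositions showing that w ≤ k for the remaining sentence. NP-hardness for fixed k ≥ 2 already holds for conjunctive queries [16]. This proves Theorem B.

## 7. Proofs of Theorems A and C

In this section, sentences are prenex. In their block forms we identify each copy of a variable with its original. Variables on a single branch remain distinct.

### Algorithms

The first algorithm is a consistency procedure of the kind used in [9, 16]. It does not compute the core.

**Proposition 7.1.** *For fixed k, sentences φ with w(core φ) ≤ k can be evaluated in polynomial time.*

*Proof.* Consider families $\mathcal P$ of partial assignments, each defined on at most k variables, that satisfy the following for all $p\in\mathcal P$.

1. p satisfies every atom of φ whose variables it covers.
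2. Every restriction of p is in $\mathcal P$.
3. If |dom p| < k and v ∉ dom p, then some extension of p to v is in $\mathcal P$.
4. If, in addition, v is universal and comes after all of dom p, then every extension of p to v is in $\mathcal P$.

Compute the largest such family by repeated deletion, and accept if it is nonempty. If A ⊨ φ, the restrictions of the plays of a winning strategy form a nonempty family.

Conversely, let $\mathcal P$ be nonempty. The core has the same prefix as φ and a subset of its atoms. We show by induction on its blocks that every $p\in\mathcal P$ with domain $F_t$ satisfies $\varphi_t$.

Since $|I_t|\le k$, property (O) and condition 4 put every extension of p to $I_t$ in $\mathcal P$. Fix such an extension. Traverse a tree decomposition of $H_t$ with bags of size at most k, starting at a bag containing $I_t$. Conditions 2 and 3 extend the assignment to $Y_t$ so that its restriction to each bag lies in $\mathcal P$. The atoms of t hold by condition 1, and its children hold by induction.

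At the root we obtain A ⊨ core φ. ∎

**Proposition 7.2.** *Model checking is fixed-parameter tractable if sw(core φ) is bounded.*

*Proof.* Replace φ by its core, and let sw(φ) ≤ c. Let $L_t$ be the set of assignments to $I_t$ that are compatible with some satisfying tuple of each atom of φ. This is a join of projections, as used in [1]. By (R4), it can be listed in time $f(\varphi)\|A\|^{c+O(1)}$.

Compute two relations for each block, from the leaves upward.

- $G_t$ consists of the members of $L_t$ that have an extension to $Y_t$ satisfying $\mathrm{At}_t$ and the relations $G'_u$ of all children u.
- $G'_t$ consists of the assignments to $F_t$ all of whose extensions to $X_t$ lie in $G_t$.

Testing a member of $L_t$ is a CSP with hypergraph $H_t[Y_t]$, so (R3) applies. We obtain $G'_t$ by grouping and counting the tuples of $G_t$. Accept if $G_{\rm root}$ is nonempty.

By induction, members of $G_t$ satisfy $\psi_t$. So the algorithm accepts only true sentences.

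Conversely, fix a winning strategy for the prenex sentence. We claim that every play restricts to a member of $G_t$ and to a member of $G'_t$. The first claim holds by induction, because the play satisfies all atoms. The second follows from the first, because by (O) player ∀ can vary $X_t$ freely without changing the values on $F_t$. ∎

### Hardness

Let $\varphi^\circ$ be the prenex sentence φ with a separate sort for each variable and a separate symbol for each atom. Its structures are the structures for $\varphi^*$ in which all copies of a variable have the same domain. Let $\Psi^\circ=\{\varphi^\circ:\varphi\in\Psi\}$. The bounded-arity part of the next proposition is essentially the hardness theorem of [10].

**Proposition 7.3.** *Let Ψ be recursively enumerable. Suppose that sw is unbounded on Ψ, or that Ψ has bounded arity and w is unbounded on Ψ. Then $\mathrm{MC}(\Psi^\circ)$ is W[1]-hard or coW[1]-hard.*

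*Proof.* **Case 1: $\rho^*(I_t)$ is unbounded.** By subadditivity, $\rho^*$ is unbounded on the existential parts of the interfaces or on their universal parts. Fix a kind for which it is unbounded.

Let a graph G with n vertices and at least one edge be given, together with k ≥ 2. Enumerate Ψ to find a block t whose interface part J, of the fixed kind, has $\rho^*(J)\ge2k$. This block is proper, because the root and the atomic blocks have $\rho^*(I_t)\le1$.

By linear programming duality, there are rational weights $\mu:J\to[0,1]$ with total at least 2k and with total at most 1 on each atom. Greedily choose disjoint sets $J_1,\dots,J_k\subseteq J$ with $1\le\mu(J_i)<2$. Give each variable v of these sets a domain of size $\lceil n^{\mu(v)}\rceil$. The set $D_i$ of assignments to $J_i$ then has between n and $f(\varphi)n^2$ elements. Fix surjections $\delta_i:D_i\to V(G)$.

Isolate t and make it a star. The elements of W are tuples (i, j, d, d′) with i < j, $d\in D_i$ and $d'\in D_j$. Such an element requires that $J_i$ is assigned d and $J_j$ is assigned d′.

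- If J is universal, let W contain the tuples for which $\delta_i(d)$ and $\delta_j(d')$ are equal or nonadjacent. The sentence is true exactly when G has no k-clique.
- If J is existential, let W contain the tuples for which these vertices are adjacent. Let one variable $x\in X_t$ range over the pairs i < j, and require x = (i, j). Since x is quantified after J, the sentence is true exactly when G has a k-clique.

Each atom has weight at most 1. So every relation, including the full ones, has at most $f(\varphi)\,n\,|W|$ tuples. This is an fpt reduction from Clique or its complement.

**Case 2: $\rho^*(I_t)$ is bounded.** The hypergraphs $H_t[Y_t]$ form a recursively enumerable class. If sw is unbounded, CSP on this class is W[1]-hard by (R2).

If instead the arity is bounded and w is unbounded, then the sizes $|I_t|$ are bounded. Since $\mathrm{tw}(H_t)\le|I_t|+\mathrm{tw}(H_t[Y_t])$, the class has unbounded treewidth. Each edge lies within an atom or an interface, so edge sizes are bounded and (R1) applies.

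Take a CSP instance with hypergraph $H_t[Y_t]$. We may assume that it has one nonempty relation $R_e$ for each edge e. Isolate t, and give the variables of $Y_t$ the domain of the instance. Make each conjunct with trace e on $Y_t$ express $R_e$. This is direct for atoms and atomic children. For a proper child, use a star with $W=R_e$, requiring each $v\in e$ to equal its coordinate in ω. Conjuncts with empty trace are made true.

The resulting sentence is true exactly when the instance is satisfiable. ∎

To prove Theorems A and C, apply Proposition 7.3 to Ψ = {core φ : φ ∈ Φ}, which is recursively enumerable by Lemma 2.1.

Under assumption (ii) of Theorem C, we have $\Psi^\circ=\Phi$ up to renaming. In the other cases, the number of universal variables per atom is bounded. Then the second map of Theorem 4.1 reduces $\mathrm{MC}(\Psi^\circ)$ to MC(Φ); a sentence of Φ with the given core is found by enumeration.

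The upper bounds are Propositions 7.1 and 7.2. ∎

## 8. Adding disjunction and negation

### Boolean combinations

**Theorem D.** *The minimum number of variables needed to express a Boolean combination of QC sentences in first-order logic is computable. If FPT ≠ W[1], a recursively enumerable, bounded-arity class of such combinations has fixed-parameter tractable model checking exactly when this number is bounded.*

*Proof.* We use interpolation, as in [14]. Write [χ] for the indicator function of a sentence χ. Expanding the Boolean operations and collecting equivalent terms gives a computable expression

$$[\chi]=\sum_i c_i[\theta_i].$$

Here the $c_i$ are nonzero integers, and the $\theta_i$ are pairwise inequivalent QC sentences, possibly including "true". In particular, χ is a Boolean combination of the $\theta_i$.

Fix i. For each j ≠ i, choose a finite structure $M_j$ on which $\theta_i$ and $\theta_j$ differ. Define an operator on functions of structures by

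$$(T_jF)(A)=F(A\times M_j)-[\theta_j](M_j)\,F(A).$$

By (1), $T_j$ multiplies each $[\theta_\ell]$ by the constant $[\theta_\ell](M_j)-[\theta_j](M_j)$. Applying all the $T_j$ to [χ] therefore leaves a nonzero multiple of $[\theta_i]$.

So the truth of $\theta_i$ in A is determined by the truth of χ in finitely many products A × M, where the structures M depend only on χ. These products are local maps. By Section 6, χ has a k-variable equivalent exactly when every $\theta_i$ does. The same identity gives an fpt Turing reduction from the $\theta_i$ to χ, and Theorem A applies. ∎

### The classification fails for unrestricted disjunction

Consider the positive, equality-free sentences

$$\forall x\forall y\,(Exy\vee Nxy)\ \wedge\ \Big(\exists x\,Nxx\ \vee\ \exists xyz\,(Exy\wedge Exz\wedge Nyz)\ \vee\ \exists x_1\dots x_k\bigwedge_{i<j}Nx_ix_j\Big).$$

Suppose the first conjunct holds and the first two disjuncts fail. Then E is an equivalence relation and N is its complement, so the last disjunct says that there are at least k classes. Hence these sentences can be evaluated in polynomial time.

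However, the k-th sentence needs k first-order variables. When E is equality and N is inequality, it distinguishes a k-element set from a (k − 1)-element set.

### The conjecture of Adler and Weyer

Adler and Weyer [2] translate every formula with first-order tree-width fotw < k into a k-variable formula, at non-elementary cost. They conjecture that this cost is unavoidable, and ask whether an evaluation algorithm can avoid it. For QC sentences, the optimal rewriting of Theorem B has polynomial size. In general, the cost is already unavoidable at fotw = 1.

**Theorem E.** *(a) For every k ≥ 2, there is no elementary bound on the length of the shortest k-variable equivalent of a sentence with fotw ≤ 1.*

*(b) Unless FPT = W[1], sentences with fotw ≤ 1 cannot be evaluated in time $g(|\varphi|)\|A\|^{O(1)}$ with g elementary.*

*Proof.* We combine a succinct encoding of numbers in the style of [18] with a circuit argument in the style of [3].

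Let T(0) = 1 and $T(h+1)=2^{T(h)}$. On {0, …, n − 1}, let E(i, j) mean that bit j of i is 1. Let $\mathrm{eq}_0$ be the empty conjunction. Let $\mathrm{eq}_{h+1}(x,y)$ be the conjunction of

$$\forall x'\big(\neg Exx'\vee\exists y'(Eyy'\wedge\mathrm{eq}_h(x',y'))\big)$$

and the same formula with x and y exchanged. By induction, $\mathrm{eq}_h$ defines equality on the numbers below T(h).

Let G be a graph on {0, …, n − 1}, where n ≤ T(h). Add an element for each ordered pair of vertices. Let L and R link each pair to its two components, and let P mark the edges. Pair elements behave like the number 0 in $\mathrm{eq}_h$. So G has an m-clique exactly when this structure satisfies

$$\kappa_{m,h}=\exists x_1\dots x_m\bigwedge_{i<j}\exists p\,u\,v\,\big(Pp\wedge Lpu\wedge Rpv\wedge\mathrm{eq}_h(x_i,u)\wedge\mathrm{eq}_h(x_j,v)\big).$$

This sentence has $m^22^{O(h)}$ symbols.

Rename its bound variables apart. Each variable then shares an atom with at most one variable quantified above it. Order the variables by alternation depth, breaking ties by depth in the syntax tree. This is an elimination ordering of width at most 1. By [2, Theorem 3.1 and Section 3.4], $\mathrm{fotw}(\kappa_{m,h})\le1$.

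For (b), take $h=O(\log^*n)$. We may assume that g is monotone. If g is elementary, then

$$g(m^22^{O(h)})\le g(m^4)+g(2^{O(h)})\le g(m^4)+O(n).$$

So the assumed algorithm would put Clique in FPT.

For (a), we use Rossman's theorem [26]: for fixed m and large n, unbounded fan-in circuits of size $O(n^{m/4})$ and depth $o(\log n/\log\log n)$ cannot decide m-Clique on n vertices. Fix m = 8k + 8 and let n = T(h). The structure has $O(n^2)$ elements. So a k-variable equivalent of $\kappa_{m,h}$ of length s gives a circuit for m-Clique of depth O(s) and size $O(s\,n^{2k})$. If s were bounded by an elementary function of h, then s = o(log log n). This contradicts Rossman's theorem. ∎
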